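\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathsf T}

\title{Random colorings of hypergraphs with few edges:\\ a polynomial improvement for property B}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

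\begin{abstract}
Let $m(k,r)$ be the least number of edges in a $k$-uniform hypergraph that is not $r$-colorable. For every fixed $r\ge2$ and all sufficiently large $k$, we prove that
\[
m(k,r)>k^{1-\frac1r+\frac1{50r}}\,r^k .
\]
In particular, every $k$-uniform hypergraph with at most $k^{0.51}2^k$ edges is $2$-colorable. This improves the bounds of Radhakrishnan and Srinivasan ($r=2$) and of Cherkashin and Kozik ($r\ge3$) for the Erd\H{o}s--Hajnal problem by a power of $k$.

We color the vertices one at a time and control the weighted degrees by a second-moment bound. In recent work on uncrowded hypergraphs, such bounds come from the absence of short cycles. Here we obtain one with no structural hypothesis, by correlating the random choices and by setting aside edges that a typical coloring cannot make monochromatic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

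A hypergraph is \emph{$k$-uniform} if all its edges have size $k$. It is \emph{$r$-colorable} if its vertex set can be split into $r$ \emph{independent sets}, that is, sets containing no edge. How sparse must a hypergraph be for such a partition to exist?

When $k$ is fixed and short cycles are forbidden, random procedures give very precise answers. Dhawan, Methuku, and Vo~\cite{DMV} colored uncrowded hypergraphs (those of girth at least $5$) up to the shattering threshold. Dhawan, Li, Methuku, Vo, and Yuan~\cite{DLMVY} found the asymptotically largest fractional chromatic number of a $d$-degenerate uncrowded hypergraph; the upper bound was also obtained by Yu and Zhang~\cite{YZ}. The procedure in~\cite{DLMVY} exposes one vertex at a time, maintains weights that are martingales, and withholds vertices whose weights become large. A second-moment estimate shows that few vertices are withheld, and it is in this estimate that cycles of lengths $3$ and $4$ must be excluded.

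We study what a procedure of this kind can achieve when nothing is assumed about cycles. The basic question in that setting goes back to Erd\H{o}s and Hajnal~\cite{EH}. Let $m(k,r)$ be the least number of edges in a $k$-uniform hypergraph that is not $r$-colorable. Since $2$-colorability is traditionally called \emph{property B}, the case $r=2$ is known as the property B problem. Erd\H{o}s~\cite{E1,E2} proved
\[
2^{k-1}\le m(k,2)=O(k^22^k),
\]
and Erd\H{o}s and Lov\'asz~\cite{EL} suggested that $k2^k$ may be the true order. Beck~\cite{Beck} raised the lower bound to $k^{1/3-o(1)}2^k$ by recoloring vertices of monochromatic edges. To our knowledge, the following has remained the best lower bound up to a constant factor; see the survey~\cite{RC}.

\begin{theorem}[Radhakrishnan--Srinivasan~\cite{RS} for $r=2$; Cherkashin--Kozik~\cite{CK}]\label{thm:old}
For every fixed $r\ge2$, we have $m(k,r)=\Omega\big((k/\log k)^{1-1/r}\,r^k\big)$.
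\end{theorem}

\subsection{Main results}

We increase the exponent of $k$ in Theorem~\ref{thm:old} for every number of colors.

\begin{theorem}\label{thm:main}
For every integer $r\ge2$ there is $k_0$ such that, for all $k\ge k_0$,
\[
m(k,r)>k^{1-\frac1r+\frac1{50r}}\,r^k .
\]
In particular, $m(k,2)>k^{0.51}2^k$ for all sufficiently large $k$.
\end{theorem}

We have not optimized the constant $1/50$.

As Erd\H{o}s, Rubin, and Taylor~\cite{ERT} observed, bounds on $m(k,2)$ transfer to list coloring. Given lists of size $k$ on a bipartite graph, regard the lists as the edges of a hypergraph. A proper $2$-coloring of this hypergraph divides the palette between the two sides so that every vertex keeps a color. Theorem~\ref{thm:main} therefore has the following consequence.

\begin{corollary}
Every bipartite graph on $N$ vertices has list chromatic number at most
\[
\log_2N-0.51\log_2\log_2N+O(1).
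\]
\end{corollary}

\subsection{Notation and terminology}

We always assume that $k$ is large and write $L=\log k$ for its natural logarithm. The notation $X\lesssim Y$ means that $X\le L^CY$ for an absolute constant $C$. We fix
\begin{equation}\label{eq:par}
\mu=k^{0.511},\qquad \eps=k^{-1/11},\qquad \rho=\sqrt\eps,\qquad j=\rho k,\qquad d_0=\frac{L^7\mu}{k},\qquad n=k^{20}.
\end{equation}

A \emph{constraint} on $V$ is a set $e\subseteq V$ together with a sign $\sigma_e\in\{\pm1\}$. A coloring $\chi\in\{\pm1\}^V$ \emph{violates} $e$ if $\chi_v=\sigma_e$ for all $v\in e$. Families of constraints may have repeated members. The \emph{weight} of $e$ at $x\in[-1,1]^V$ is
\[
w_e=w_e(x)=\prod_{v\in e}\frac{1+\sigma_ex_v}{2}.
\]
This is the probability that independent colors with means $x_v$ violate $e$.

Vectors indexed by subsets of $V$ are extended by zero, and $z(e)=\sum_{v\in e}z_v$. Absolute values, positive parts, and inequalities between vectors are coordinatewise. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, $\langle\cdot,\cdot\rangle$ for the entrywise inner product, and $M_v$ for column $v$ of a matrix $M$.

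We use Freedman's inequality~\cite{F} in the following form. If a martingale starts at $0$, has increments of absolute value at most $D$, and has total conditional variance at most $s$, then its absolute value ever reaches $a$ with probability at most $2\exp(-a^2/(2s+2Da))$.

We also use the Lov\'asz Local Lemma~\cite{EL}, with the standard bound on the conditional distribution~\cite[Theorem~2.1]{HSS}. The form below results from giving each bad event twice its probability as its parameter.

\begin{lemma}[Local Lemma]\label{lem:LLL}
Consider finitely many bad events, each determined by a nonempty subset of a family of independent variables. Call the sum of the probabilities of the bad events using a variable its \emph{load}. Suppose that, for every bad event, the loads of its variables sum to at most $1/4$. Then with positive probability no bad event occurs. Moreover, if $f\ge0$ is determined by variables of total load $s$, then
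\[
\E[f\mid\text{no bad event occurs}]\le \exp(4s)\,\E[f].
\]
\end{lemma}

\subsection{Organization of the paper}

Section~\ref{sec:overview} describes the argument. Section~\ref{sec:reduction} reduces Theorem~\ref{thm:main} to a statement about constraints with small weighted degrees. Section~\ref{sec:procedure} analyzes the random procedure, and Section~\ref{sec:finish} completes the coloring that it produces. Section~\ref{sec:conclusion} contains two open problems.

\section{Proof overview}\label{sec:overview}

The main case is $r=2$. Each edge gives two constraints, whose total weight at $x=0$ is at most $\mu$. Let $d_v$ be the total weight of the constraints containing $v$. After some preparation, we may assume that $d_v\le d_0\approx\mu/k$ for every $v$.

Radhakrishnan and Srinivasan~\cite{RS} also proved a local version of their theorem. Up to logarithms, it handles constraints of size $j$ whenever all weighted degrees are at most $j^{-1/2}$. For $j=k$ this again requires $\mu\le\sqrt k$. The requirement becomes weaker, however, as the constraints become shorter. Our plan is to color all but a $\rho$-fraction of the vertices \emph{without increasing the degrees of the others}, and then to apply the local argument.

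\subsection{Controlling the second moment}

Let $M_{uv}$ be the total weight of the constraints containing both $u$ and $v$. Coloring $u$ at random can change $d_v$ by about $M_{uv}$. Over the whole process, the total variance of the degrees is therefore governed by $\|M\|_F^2$, which can have order $\mu^2$ or more. This is comparable to $\|d\|^2$, and we need to save a power of $k$. We do so in three ways.

First, whenever we color a vertex, we slightly bias the others so as to cancel its effect along the top eigenvectors of $M$. Second, we give pairs with unusually large $M_{uv}$ small opposite biases. This lowers the total weight, so such pairs cannot contribute much over time. Up to a negligible error, neither operation increases the expected weight of any constraint. Steering a random walk in this way is familiar from discrepancy theory~\cite{Bansal,LM} and stochastic localization~\cite{Eldan}.

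Third, we set some constraints aside. For a fixed unit vector $z\ge0$, a typical coloring is nearly balanced with respect to $z$. If $z(e)$ is large, then a balanced coloring is far less likely to violate $e$ than $w_e$ suggests. The same effect makes hypergraphs with few vertices easier to color~\cite{E3}. It is strong enough to survive a union bound over $\exp(k^{\Omega(1)})$ vectors $z$, which we call \emph{tests}.

The key point, Lemma~\ref{lem:frob}, is that the tests account for the variance left by the first two operations. That variance is a signed sum of terms $w_e\,y_e(e)$, where $y_e$ is a vector of small average norm. Although $y_e$ depends on $e$, it can be approximated from a short list of vertices, so a single family of tests covers all $e$. This resembles the use of fingerprints in the container method~\cite{KW}. The approximation combines Maurey's sampling argument~\cite{Pisier} with a perceptron argument as in~\cite{Zhang}.

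\subsection{Completing the coloring}

As in~\cite{DLMVY}, the procedure withholds vertices that have become heavy, and the second-moment bound shows that they contribute little. We color them together with the reserved vertices, using the recoloring method of~\cite{Beck,RS} and the Local Lemma. The resulting distribution is close enough to a product distribution that the tests remain valid.

\section{Reduction to constraints with small degrees}\label{sec:reduction}

The following proposition is the core of the paper. Recall the parameters in~\eqref{eq:par}.

\begin{proposition}\label{prop:key}
Let $\cF$ be a family of constraints on a set $V$ of size $n$, let $B\subseteq V$, and let $\cF_0$ consist of those $e\in\cF$ with $\big||e\cap B|-j\big|\le 2j/L$. Suppose that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|e|\le k$ and $|e\cap B|\le2j$ for all $e\in\cF$, and $\sum_{e\in\cF}2^{-|e|}\le L\mu$;
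\item $\sum_{e\in\cF\setminus\cF_0}2^{-|e|}\le k^{-15}$;
\item $\sum_{e\in\cF_0:\,v\in e}2^{-|e|}\le d_0$ for all $v\in V$.
\end{enumerate}
Then some coloring violates no member of $\cF$.
\end{proposition}

We first deduce Theorem~\ref{thm:main}, beginning with a slightly stronger form of the case $r=2$.

\begin{corollary}\label{cor:two}
Every $k$-uniform hypergraph with at most $\mu2^{k-1}$ edges is $2$-colorable.
\end{corollary}

\begin{proof}
Replace each edge by two constraints of opposite signs. We modify this family in three steps. In each step, a coloring violating none of the new constraints gives one violating none of the old ones.

\emph{Step 1: identifying vertices.} Apply a uniformly random map from the vertex set to $V=\{1,\dots,n\}$. If a given constraint loses $X$ vertices through identifications, then $\E[2^X]\le(1+k/n)^k$. Since $2^X\le2(2^X-1)$ for $X\ge1$, the constraints that lose a vertex have expected total weight at most $4\mu k^2/n\le k^{-17}$. Fix a map for which their weight is at most $k^{-17}$. The total weight is now at most $2\mu$.

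\emph{Step 2: coloring heavy vertices.} Start at $x=0$. While some uncolored vertex $v$ has $\sum_{e\ni v}w_e>d_0$, set $x_v=\pm1$ by a fair coin. Let $H$ be the set of colored vertices. Every $w_e$ is a martingale, and each step decreases $\sum_ew_e|e\setminus H|$ by more than $d_0$ in expectation. Hence, at the end,
\[
\E[x(H)^2]=\E|H|\le 2\mu k/d_0=2k^2/L^7.
\]
Put $\theta=L^3/k$. With probability $1-o(1)$, we have $\theta^2|H|\le1$ and $\theta|x(H)|\le1$. For each $e$, the quantity
\[
w_e\exp\big(\theta|e\cap H|-\theta\sigma_e\,x(H)-\theta^2|H|/2\big)
\]
is a supermartingale: its expected multiplier is $\exp(-\theta^2/2)$ when $v\in e$, and $\exp(-\theta^2/2)\cosh\theta$ otherwise. On the event above, the constraints with $|e\cap H|\ge k/L$ thus contribute at most $2\mu\exp(3/2-L^2)$ to the expected total weight.

Discard the constraints of weight zero, and delete $H$ from the others. By Markov's inequality, there is an outcome in which the total weight is at most $L\mu/2$ and the constraints of size less than $(1-1/L)k$ have total weight at most $k^{-16}$. All weighted degrees are at most $d_0$.

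\emph{Step 3: choosing $B$.} Put each vertex in $B$ independently with probability $\rho$. If $|e|\ge(1-1/L)k$, then $\big||e\cap B|-j\big|>2j/L$ with probability at most $2\exp(-j/(3L^2))$. Whenever $|e\cap B|>2j$, delete vertices of $B$ from $e$ until $\lfloor2j\rfloor$ remain. This multiplies its weight by at most $2^{|e\cap B|-2j+1}$, a random variable of expectation at most $2(1+\rho)^k4^{-j}=\exp(-\Omega(j))$. So (ii) holds for some choice of $B$. Then (i) and (iii) hold too, and Proposition~\ref{prop:key} applies.
\end{proof}

For more colors, we combine Corollary~\ref{cor:two} with the random ordering method of Pluh\'ar~\cite{P} and Cherkashin and Kozik~\cite{CK}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $r\ge3$, and implied constants in this proof may depend on $r$. Let $\nu=k^{1-1/r+1/(50r)}$, so that $\nu^{r/2}k^{1-r/2}=k^{0.51}$, and let $\cH$ be $k$-uniform with $m\le\nu r^k$ edges. Give its vertices independent uniform times in $[0,1]$. A \emph{chain} is a sequence of edges in which the latest vertex of each edge is the earliest vertex of the next.

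Let $V'$ be the set of vertices at which a chain of $r-2$ edges starts. In $\cH-V'$, color each vertex by the number of edges in a longest chain ending there. This coloring is proper and uses at most $r-2$ colors. By Corollary~\ref{cor:two}, it suffices to find times for which $\cH[V']$ has $O(L^{r-2}k^{0.51}2^k)$ edges.

The times of a given edge fit in an interval of length $s$ with probability at most $ks^{k-1}$. So, with probability $1-o(1)$, every edge spans an interval of length at least $(1-3L/k)/r$. We count only outcomes with this property. Define $y=O(L)$ by $\exp(y)=(k/\nu)^{(r-2)/2}$, and let $s_0=(2/r)\exp(-y/k)$. The expected number of edges with all times at most $s_0$ is $ms_0^k\le k^{0.51}2^k$.

Every other edge of $\cH[V']$ begins a chain of $r-1$ edges whose junction vertices have times $s_0<s_1<\dots<s_{r-2}$. The bound on spans forces $s_i=(i+1)/r+O(L/k)$ for each $i$. A sequence of edges that can form a chain determines its junction vertices. Given such times for them, the AM--GM inequality bounds the probability that it forms a chain by $O(\psi(s_1)^k)$, where
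\[
\psi(s)=s\Big(\frac{1-s}{r-2}\Big)^{r-2}.
\]
As $\psi$ decreases on $[1/(r-1),1]$, we have $\psi(s_1)^k\le\psi(s_0)^k\le2^kr^{-k(r-1)}\exp(y)$. The expected number of these chains is therefore at most
\[
m^{r-1}\cdot O\big((L/k)^{r-2}\big)\cdot2^kr^{-k(r-1)}\exp(y)=O\big(L^{r-2}k^{0.51}2^k\big).
\]
Markov's inequality completes the proof.
\end{proof}

\section{The random coloring procedure}\label{sec:procedure}

Fix $\cF$, $\cF_0$, and $B$ as in Proposition~\ref{prop:key}, and set
\[
\lambda=\eps^5\mu,\quad \beta=\Big(\frac{8Ld_0}{\lambda}\Big)^2,\quad \gamma=\frac1{4L^2\eps^2\mu},\quad t=\lceil L^{11}\eps^{-4}\rceil,\quad \alpha=\frac{4k\beta}{n},\quad i_*=\lceil4n\log n\rceil.
\]
Since $\eps^{-11}=k$, we have $k\beta\lesssim\eps$ and $\alpha i_*=o(1)$.

\subsection{The algorithm}

A state consists of a point $x\in[-1,1]^V$ and a family $\cA\subseteq\cF_0$ of \emph{active} constraints. Let $A=\{v:|x_v|<1\}$ be the set of \emph{uncolored} vertices, and let $\one_e\in\R^A$ be the indicator of $e\cap A$. Define
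\[
M=\sum_{e\in\cA}w_e\one_e\one_e^\T,\qquad d_v=M_{vv},\qquad U=\{v\in A\setminus B: d_v\le2d_0\}.
\]
Only vertices in $U$ can be colored in the current round. Let $S_{uv}=M_{uv}$ if $u\ne v$ and $M_{uv}>d_ud_v/(\eps^2\mu)$, and let $S_{uv}=0$ otherwise.

For a sign $\sigma$, put $a^\sigma(v)=\sqrt{(1-\sigma x_v)/(1+\sigma x_v)}$. For $e\in\cF$, let $a_e\in\R^U$ have entries $a^{\sigma_e}(v)$ on $e\cap U$ and $0$ elsewhere. Define the $U\times U$ matrices
\[
T=\sum_{e\in\cA}w_ea_ea_e^\T,\qquad R=(I+T^2/\lambda^2)^{-1},\qquad Q=I-R.
\]
Finally, decompose the $A\times U$ matrix
\[
\sum_{e\in\cA}\sigma_ew_e\one_ea_e^\T=D+N,\qquad N=N'+N'',
\]
where $D$ consists of the entries in positions $(u,u)$, and $N''$ consists of the entries in the support of $S$.

A \emph{test} is a pair $(z,b)$ with $z\in\R^A_{\ge0}$ and $b\ge L$. A constraint $e$ \emph{fails} it if $z(e)>b\|z\|$. We use two kinds.

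\begin{itemize}
\item Let $\widehat M$ be obtained by rounding each nonzero entry of $M$ up to an integer power of $2$. The \emph{coarse tests} are the pairs $(z,L)$, where $z$ is a column or the diagonal of $\widehat M$.
\item Let $f_v\in\R^U$ be row $v$ of $N'$ divided by $4Ld_v$, with $f_v=0$ if $d_v=0$. Let $\cY$ be the set of vectors
\begin{equation}\label{eq:Y}
\hat y=\frac kt\sum_{i=1}^{t_1}a^\sigma(u_i)N'_{u_i}-\frac{\eps}{4L}\sum_{i=1}^{t_2}s_iN'f_{v_i},
\end{equation}
where $0\le t_1,t_2\le t$, $u_i\in U$, $v_i\in A$, and $\sigma,s_i\in\{\pm1\}$. The \emph{fine tests} are the pairs $\big((|\hat y|-2\eps d)_+,\,L\sqrt t\big)$ with $\hat y\in\cY$. There are at most $2(n+1)^t(2n+1)^t\le\exp(50tL)$ of them.
\end{itemize}

\begin{algorithm}\label{alg}
Start with $x=0$ and $\cA=\cF_0$, and perform $i_*$ rounds as follows.
\begin{enumerate}[label=(\Alph*),itemsep=3pt]
\item\label{st:prune} Run the coarse tests and deactivate every constraint that fails one. Recompute $\widehat M$ and repeat until no active constraint fails.
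\item\label{st:fine} Compute the matrices above and run the fine tests.
\item\label{st:move} Perform one of the following steps, each with probability $1/2$.
\begin{enumerate}[label=(\Roman*),itemsep=3pt]
\item \emph{Coloring step.} Pick $u\in V$ uniformly. If $u\notin U$, do nothing. Otherwise draw $\chi_u\in\{\pm1\}$ with mean $x_u$, and let
\begin{equation}\label{eq:xi}
\xi_u=\frac{\chi_u-x_u}{\sqrt{1-x_u^2}}.
\end{equation}
Set $x_u=\chi_u$, and subtract $\xi_uQ_{uv}\sqrt{1-x_v^2}$ from $x_v$ for every $v\in U\setminus\{u\}$.
\item \emph{Pair step.} Pick at most one pair, choosing $\{u,v\}$ with $S_{uv}>0$ with probability
\[
q_{uv}=\frac{\gamma S_{uv}(d_u+d_v)^2}{2n\,d_ud_v}.
\]
Draw a uniform sign $s$. Add $s\rho d_v/(d_u+d_v)$ to $x_u$, and subtract $s\rho d_u/(d_u+d_v)$ from $x_v$.
\end{enumerate}
\item Deactivate the constraints that failed a test in~\ref{st:fine}. \emph{Abort} if $\sum_{e\in\cF}w_e>L^2\mu$, or if $|x_v|>1/L$ for some uncolored $v$.
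\end{enumerate}
\end{algorithm}

Throughout a round that is performed, we have $a^\sigma(v)=1+O(1/L)$ for $v\in A$. The vertices of $B$ stay uncolored. The goal of this section is the following lemma.

\begin{lemma}\label{lem:success}
With probability $1-o(1)$, Algorithm~\ref{alg} does not abort and its final degree vector $d\in\R^A$ satisfies
\begin{equation}\label{eq:final}
\|d\|\lesssim\sqrt\rho\,\mu\qquad\text{and}\qquad\|(d-2d_0)_+\|\lesssim\rho\mu.
\end{equation}
\end{lemma}

We first record what the coarse tests give. From now on, quantities attached to a round refer to the state after~\ref{st:prune}, and expectations within a round are conditional on the past.

\begin{lemma}\label{lem:basic}
Step~\ref{st:prune} runs at most $k^{62}$ tests. Afterwards, the following hold for all $v\in A$ and $e\in\cA$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|M_v\|\le2Ld_v$ and $M_v(e)\le4L^2d_v$. Each of $\|d\|$, $d(e)$, and $\|M\|_F$ is $\lesssim\mu$.
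\item $\gamma\sum_uS_{uv}d_u\le d_v$, and $\sum_{\{u,u'\}}q_{uu'}\le1$.
\item $0\preceq Q\preceq I$ and $\|RTR\|\le\lambda$. Every entry of $Q$ has absolute value at most $\beta$, and every column has squared norm at most $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Nonzero entries of $M$ lie in $[3^{-k},k]$ and can only decrease during~\ref{st:prune}. So $\widehat M$ takes at most $2kn^2+1$ values, each giving at most $n+1$ tests.

For (i), every active $e$ has $M_v(e)\le\widehat M_v(e)\le L\|\widehat M_v\|\le2L\|M_v\|$. Hence
\[
\|M_v\|^2=\sum_{e\in\cA:\,v\in e}w_eM_v(e)\le2Ld_v\|M_v\|.
\]
In the same way, $d(e)\le2L\|d\|$ and $\|d\|^2=\sum_{e\in\cA}w_ed(e)\le2L^3\mu\|d\|$. Also $\|M\|_F\le2L\|d\|$.

For (ii), we may assume $d_v>0$. The definition of $S$ gives $\sum_uS_{uv}d_u\le\eps^2\mu\|M_v\|^2/d_v\le d_v/\gamma$. Using $(d_u+d_v)^2\le2(d_u^2+d_v^2)$, we obtain
\[
\sum_{\{u,v\}}q_{uv}\le\frac\gamma n\sum_{v:\,d_v>0}\frac1{d_v}\sum_uS_{uv}d_u\le1.
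\]

The first two assertions in (iii) follow by diagonalizing $T$, as does $Q\preceq T^2/\lambda^2$. For $u\in U$ we have $\|T_u\|\le2\|M_u\|\le8Ld_0$, so $Q_{uu}\le\beta$. Finally, $|Q_{uv}|\le\sqrt{Q_{uu}Q_{vv}}$ and $\|Q_u\|^2=(Q^2)_{uu}\le Q_{uu}$.
\end{proof}

\subsection{Evolution of the weights}

For $e\in\cF$, let $X_e$ be the factor by which~\ref{st:move} multiplies $\prod_{v\in e\cap A}(1+\sigma_ex_v)$, and hence $w_e$. For $u\in U$, put
\[
\kappa_e=\sqrt{a_e^\T Qa_e},\qquad \ell_e(u)=\sum_{v\ne u}Q_{uv}a_e(v),\qquad
g_e(u)=\begin{cases}-a_e(u)\ell_e(u)&\text{if }u\in e,\\ \tfrac23\ell_e(u)^2&\text{if }u\notin e.\end{cases}
\]
Since $\ell_e(u)=(Qa_e)_u-Q_{uu}a_e(u)$, Lemma~\ref{lem:basic}(iii) and Cauchy--Schwarz give
\begin{equation}\label{eq:ell}
|\ell_e(u)|\le\min\big\{2k\beta,\ \sqrt\beta\,\kappa_e+2\beta\big\},\qquad \|\ell_e\|\le\kappa_e+\beta\sqrt{2k},\qquad |g_e(u)|\le4k\beta.
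\end{equation}
The next lemma applies to inactive constraints as well. Its parameter $h$ is needed only in Section~\ref{sec:finish}.

\begin{lemma}\label{lem:weights}
Let $e\in\cF$. In a coloring step at a given $u\in U$, every $h\ge0$ satisfies
\begin{equation}\label{eq:tilt}
\E\Big[X_e\exp\Big(-h\sigma_e\xi_u+\frac h2\one_e(u)-3h^2\Big)\Big]\le\exp(g_e(u)).
\end{equation}
Moreover,
\begin{equation}\label{eq:gsum}
\sum_{u\in U}\big(\exp(g_e(u))-1\big)\le3k\beta-\kappa_e^2/4.
\end{equation}
In a pair step, $\E[X_e]\le1-\frac{\gamma\eps}{8n}\one_e^\T S\one_e$.
\end{lemma}

\begin{proof}
In a coloring step at $u$,
\begin{equation}\label{eq:X}
X_e=\big(1+\sigma_e\xi_ua_e(u)\big)\prod_{v\in U\setminus\{u\}}\big(1-\sigma_e\xi_uQ_{uv}a_e(v)\big),
\end{equation}
and the product over $v$ is at most $\exp(-\sigma_e\xi_u\ell_e(u))$.

Suppose $u\in e$. The first factor in~\eqref{eq:X} has mean $1$, and it vanishes unless $\chi_u=\sigma_e$, in which case $\sigma_e\xi_u=a_e(u)\ge1/2$. This gives~\eqref{eq:tilt}. Now suppose $u\notin e$. Hoeffding's lemma gives
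\begin{equation}\label{eq:hoeff}
\E[\exp(s\xi_u)]\le\exp(0.51s^2)\qquad\text{for all }s\in\R,
\end{equation}
and~\eqref{eq:tilt} follows from $0.51(\ell+h)^2\le\frac23\ell^2+3h^2$.

Since $\ell_e(u)=o(1)$, in both cases we have $\exp(g_e(u))-1\le-a_e(u)\ell_e(u)+0.7\ell_e(u)^2$. Also $\langle a_e,\ell_e\rangle\ge\kappa_e^2-2k\beta$, while $0.7\|\ell_e\|^2\le\frac34\kappa_e^2+k\beta$ by~\eqref{eq:ell}. This proves~\eqref{eq:gsum}.

In a pair step, the increments $\Delta x_v$ have mean zero and at most two are nonzero. By the choice of $q_{uv}$ and Lemma~\ref{lem:basic}(ii),
\begin{equation}\label{eq:pair}
\E[\Delta x_u\Delta x_v]=-\frac{\gamma\eps}{2n}S_{uv}\quad(u\ne v),\qquad \E[(\Delta x_v)^2]\le\frac{\eps}{2n}.
\end{equation}
Expanding $X_e=\prod_{v\in e\cap A}\big(1+\sigma_e\Delta x_v/(1+\sigma_ex_v)\big)$ gives the last assertion.
\end{proof}

In particular, each round multiplies the expected weight of any constraint by at most $1+\alpha$. The negative terms in Lemma~\ref{lem:weights} give more. In a given round, let
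\[
K=\sum_{e\in\cA}w_e\kappa_e^2,
\]
and let $J$ be the total weight of the active constraints that fail a fine test. If $W$ is the active weight in this round and $W'$ is the active weight at its end, then
\[
\E[W']\le(1+\alpha)W-\frac{K}{8n}-\frac{\gamma\eps}{16n}\|S\|_F^2
\qquad\text{and}\qquad
\E[W']\le(1+\alpha)W-J.
\]
Here we used $\sum_{e\in\cA}w_e\one_e^\T S\one_e=\langle M,S\rangle=\|S\|_F^2$. Since $W\le L^2\mu$ and $\alpha i_*=o(1)$, summing over the rounds $i$ that are performed yields
\begin{equation}\label{eq:budget}
\frac1n\,\E\sum_iK_i\lesssim\mu,\qquad \frac1n\,\E\sum_i\|S_i\|_F^2\lesssim\eps\mu^2,\qquad \E\sum_iJ_i\lesssim\mu.
\end{equation}

\subsection{The second-moment bound}

To first order, a coloring step at $u$ changes the degree vector by $\xi_u$ times column $u$ of $NR$. We now show that this matrix is small.

\begin{lemma}\label{lem:frob}
In every round, $\|NR\|_F^2\lesssim\eps\mu^2+\eps\mu K+\|S\|_F^2+\mu J/\eps$.
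\end{lemma}

\begin{proof}
Let $F=\|N'R\|_F$. Expanding $\|NR-N'R\|_F^2$ and using $\|N''R\|_F\le2\|S\|_F$, we get
\begin{equation}\label{eq:polar}
\|NR\|_F^2+F^2\le2\langle N,N'R^2\rangle+4\|S\|_F^2.
\end{equation}
For $e\in\cA$, put $y_e=N'R^2a_e\in\R^A$. Then
\begin{equation}\label{eq:expand}
\langle N,N'R^2\rangle=\sum_{e\in\cA}\sigma_ew_e\,y_e(e)-\langle D,N'R^2\rangle.
\end{equation}
Row $v$ of $N'$ has norm at most $4Ld_v$, and the columns of $I-R^2=(I+R)Q$ have norm at most $2\sqrt\beta$. Since $N'_{uu}=0$ and $|D_{uu}|\le2d_u$, it follows that
\begin{equation}\label{eq:diag}
|\langle D,N'R^2\rangle|=|\langle D,N'(I-R^2)\rangle|\le16L\sqrt\beta\,\|d\|^2\lesssim\eps\mu^2.
\end{equation}

Write $y_e=N'a_e-N'\zeta_e$, where $\zeta_e=(I-R^2)a_e$ has norm at most $2\kappa_e$. By Lemma~\ref{lem:basic}(i),
\begin{equation}\label{eq:rowsum}
\sum_{u\in U}|N'_{vu}|a_e(u)\le4M_v(e)\le16L^2d_v\qquad(v\in A).
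\end{equation}
Coordinate $v$ of $y_e$ therefore has absolute value at most $(16L^2+8L\kappa_e)d_v$, and so
\begin{equation}\label{eq:crude}
|y_e(e)|\lesssim(1+\kappa_e)\mu.
\end{equation}
For most constraints, the fine tests give a much better estimate.

\begin{claim}\label{claim:net}
If $e\in\cA$ and $\kappa_e\le1/\eps$, then $|y_e-\hat y|\le2\eps d$ for some $\hat y\in\cY$.
\end{claim}

\begin{proof}[Proof of the claim]
Coordinates with $d_v=0$ vanish in all the vectors involved, so we ignore them.

We first approximate $N'a_e$. List the elements of $e\cap U$ and pad the list with blanks to length $k$. Draw $t$ entries independently and uniformly. An entry $u$ contributes the vector $ka_e(u)N'_u$, and a blank contributes $0$. Each contribution has mean $N'a_e$. Since $N'$ vanishes on the support of $S$ and $d_u\le2d_0$, coordinate $v$ of a contribution has absolute value at most
\[
4k\cdot\frac{2d_0d_v}{\eps^2\mu}=\frac{8L^7d_v}{\eps^2}.
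\]
By~\eqref{eq:rowsum}, its second moment is at most $128L^9d_v^2/\eps^2$. By Freedman's inequality, the average of the $t$ contributions differs from $N'a_e$ by more than $\eps d_v$ in coordinate $v$ with probability at most $\exp(-\Omega(t\eps^4/L^9))=o(1/n)$. So some sample works for all coordinates. Its average has the form of the first term in~\eqref{eq:Y}.

Next we approximate $N'\zeta_e$. Put $\delta=\eps/(4L)$ and start with $\zeta'=0$. While $|\langle f_v,\zeta_e-\zeta'\rangle|>\delta$ for some $v$, add $s\delta f_v$ to $\zeta'$, where $s$ is the sign of this inner product. As $\|f_v\|\le1$, each addition lowers $\|\zeta_e-\zeta'\|^2$ by at least $\delta^2$. There are therefore at most $4\kappa_e^2/\delta^2\le t$ additions. At the end, $|N'\zeta_e-N'\zeta'|\le\eps d$, and $N'\zeta'$ has the form of the second term in~\eqref{eq:Y}.
\end{proof}

Suppose that $e\in\cA$ has $\kappa_e\le1/\eps$ and passes all fine tests. Take $\hat y$ from Claim~\ref{claim:net} and let $z=(|\hat y|-2\eps d)_+$. Then $z\le|y_e|\le z+4\eps d$, so
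\[
|y_e(e)|\le z(e)+4\eps d(e)\le L\sqrt t\,\|y_e\|+4\eps d(e).
\]
The terms $4\eps d(e)$ have weighted sum $\lesssim\eps\mu^2$. For the other terms, note that
\[
\sum_{e\in\cA}w_e\|y_e\|^2=\operatorname{Tr}\big((N'R)(RTR)(N'R)^\T\big)\le\lambda F^2.
\]
By Cauchy--Schwarz,
\[
2L\sqrt t\sum_{e\in\cA}w_e\|y_e\|\le2L^2\sqrt{t\mu\lambda}\,F\le F^2+L^4t\mu\lambda,
\]
and $L^4t\mu\lambda\lesssim\eps\mu^2$.

By~\eqref{eq:crude}, the constraints with $\kappa_e>1/\eps$ contribute $\lesssim\eps\mu K$ to the sum in~\eqref{eq:expand}. Those with $\kappa_e\le1/\eps$ that fail a fine test contribute $\lesssim\mu J/\eps$. Substitute these bounds and~\eqref{eq:diag} into~\eqref{eq:polar}. The term $F^2$ cancels, and the lemma follows.
\end{proof}

For $v\in V$, let $\Delta_i(v)$ be the change in $d_v$ caused by~\ref{st:move} in round $i$, if that round is performed and $v$ is still uncolored after it. Otherwise let $\Delta_i(v)=0$.

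\begin{lemma}\label{lem:variance}
We have $\E\sum_i\|\Delta_i\|^2\lesssim\eps\mu^2$.
\end{lemma}

\begin{proof}
In a pair step, $|X_e-1|\le2\sum_{v\in e}|\Delta x_v|$, and so $\|\Delta_i\|^2\le8\sum_v(\Delta x_v)^2\|M_v\|^2$. By~\eqref{eq:pair}, its expectation is $\lesssim\eps\mu^2/n$.

Now consider a coloring step at $u\in U$. Expanding the logarithm of the product in~\eqref{eq:X} gives
\[
X_e-1=\sigma_e\xi_u(Ra_e)_u+O(\eta_e(u)),
\]
where
\[
\eta_e(u)=\one_e(u)\big(|\ell_e(u)|+\beta\big)+\ell_e(u)^2+\sum_{v\in e\cap U}Q_{uv}^2.
\]
By~\eqref{eq:ell}, both $\sum_{u\in e\cap U}\ell_e(u)^2$ and $\sum_u\ell_e(u)^4$ are $O(k\beta(1+\kappa_e^2))$. The last term of $\eta_e(u)$ is at most $1$, and its sum over $u$ is at most $k\beta$. Hence $\sum_u\eta_e(u)^2\lesssim\eps(1+\kappa_e^2)$.

For any real numbers $c_e$, the definition of $M$ and Cauchy--Schwarz give
\[
\Big\|\sum_{e\in\cA}w_ec_e\one_e\Big\|^2\le\|M\|\sum_{e\in\cA}w_ec_e^2.
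\]
The error terms therefore contribute vectors to $\Delta_i$ whose squared norms, summed over $u$, are $\lesssim\eps\mu(\mu+K)$.

For $v\ne u$, the main term contributes
\[
\xi_u\big((N+D)R\big)_{vu}=\xi_u(NR)_{vu}-\xi_u(DQ)_{vu}
\]
to $\Delta_i(v)$. Here $\E[\xi_u^2]=1$ and $\|DQ\|_F^2\le4\beta\|d\|^2$. Altogether, the conditional expectation of $\|\Delta_i\|^2$ is
\[
\lesssim\frac1n\big(\|NR\|_F^2+\eps\mu^2+\eps\mu K\big).
\]
Apply Lemma~\ref{lem:frob} and sum over the $i_*\lesssim n$ rounds using~\eqref{eq:budget}. The terms involving $J$ contribute $\lesssim\mu^2/(\eps n)\le\eps\mu^2$, and all the others contribute $\lesssim\eps\mu^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:success}]
The total weight after $i$ rounds, divided by $(1+\alpha)^i$, is a nonnegative supermartingale starting at a value at most $L\mu$. So the total weight ever exceeds $L^2\mu$ with probability at most $2/L$.

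For a fixed $v$, the increments of $x_v$, omitting the one that colors $v$, are martingale differences. They have absolute value at most $\rho$ and conditional variance at most $\eps/(4n)+\beta/(2n)\le\eps/n$. By Freedman's inequality and a union bound, with probability $1-o(1)$ no uncolored vertex ever has $|x_v|>1/L$. Thus the algorithm aborts with probability $o(1)$. With probability $1-o(1)$, every vertex is also picked in some coloring step, since $n(1-1/(2n))^{i_*}\le1/n$.

Let $Z_v$ be the maximum absolute value of the martingale obtained by subtracting from each $\Delta_i(v)$ its conditional mean and summing. Doob's $L^2$ inequality, Lemma~\ref{lem:variance}, and Markov's inequality show that
\begin{equation}\label{eq:Z}
\sum_vZ_v^2\lesssim\eps\mu^2=\rho^2\mu^2
\end{equation}
with probability $1-o(1)$. Assume that all these events occur.

Omitting the term $u=v$ from~\eqref{eq:gsum} increases the sum by at most $4k\beta$, so the conditional mean of $\Delta_i(v)$ is at most $\alpha d_v$. Deactivation only lowers degrees. Let $d_v^0\le d_0$ be the initial degree of $v$, and let $d_v^*$ be its largest degree while uncolored. Then $d_v^*\le d_v^0+Z_v+\alpha i_*d_v^*$, and hence
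\[
d_v^*\le\tfrac32(d_v^0+Z_v).
\]
In particular $(d_v-2d_0)_+\le\frac32Z_v$, which gives the second bound in~\eqref{eq:final}.

If $v\notin B$ is uncolored at the end, then its degree exceeded $2d_0$ when it was picked. So $Z_v\ge d_0/3$, and $d_v\le6Z_v$. For the vertices in $B$, we have
\[
\sum_{v\in B}(d_v^0)^2\le d_0\cdot2j\cdot L\mu\lesssim\rho\mu^2.
\]
Together with~\eqref{eq:Z}, these estimates give the first bound in~\eqref{eq:final}.
\end{proof}

\section{Completing the coloring}\label{sec:finish}

Let $\cS$ be the event in Lemma~\ref{lem:success}. On $\cS$, let $d$ be the final degree vector. Run the two \emph{final tests} $(d,L)$ and $((d-2d_0)_+,L)$, and deactivate the constraints that fail. We do not recompute $d$, which remains an upper bound on the active degrees. Every active constraint now satisfies
\begin{equation}\label{eq:last}
d(e)\le L\|d\|\qquad\text{and}\qquad d(e\cap B)\le4jd_0+L\|(d-2d_0)_+\|\lesssim\rho\mu.
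\end{equation}

\subsection{The active constraints}

Independently for each $v\in A$, draw a color $\chi_v$ with mean $x_v$ and a uniform time $\tau_v\in[0,1]$. Define $\xi_v$ by~\eqref{eq:xi}. Together with the colors from Algorithm~\ref{alg}, this gives $\chi\in\{\pm1\}^V$. Let $p=L/j$, and call $v$ \emph{flippable} if $v\in B$ and $\tau_v\le p$. We write $\E_0$ for expectation under this product distribution.

\begin{lemma}\label{lem:finish}
On $\cS$, there are a nonnegative multiple $\pi$ of $d$ with $\|\pi\|\le1/L$, and a distribution of $(\chi_v,\tau_v)_{v\in A}$ with expectation $\E_1$, such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Almost surely, one can change the colors of some flippable vertices so that no active constraint is violated.
\item For all bounded functions $\phi_v=\phi_v(\chi_v,\tau_v)\ge0$,
\[
\E_1\prod_{v\in A}\phi_v\le\prod_{v\in A}\Big(\E_0\phi_v+\big(\exp(\pi_v)-1\big)\big(\E_0\phi_v-\inf\phi_v\big)\Big).
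\]
\end{enumerate}
\end{lemma}

\begin{proof}
Constraints of weight zero cannot be violated, so we ignore them. For each active $e$ violated by $\chi$, mark the earliest vertex of $e\cap B$. We will change the color of every marked vertex once. Consider two types of bad events.

First, for each active $e$, there is the event that $\chi$ violates $e$ and $e$ has no flippable vertex. Its probability is $w_e(1-p)^{|e\cap B|}=O(w_e/k)$.

Second, let $e,e'$ be active constraints of opposite signs with $e\cap e'=\{v\}$ and $v\in B$. The corresponding event is that
\begin{itemize}
\item $\chi$ violates $e$, and $v$ is flippable and earliest in $e\cap B$; and
\item every $u\in e'\setminus\{v\}$ with $\chi_u\ne\sigma_{e'}$ lies in $B$ and has $\tau_u<\tau_v$.
\end{itemize}
Since $|x_u|\le1/L$ on $A$ and $e,e'\in\cF_0$, its probability is at most
\[
3w_ew_{e'}\int_0^p(1-s)^{|e\cap B|-1}\Big(1+s\Big(1+\frac3L\Big)\Big)^{|e'\cap B|}ds
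\le3p\,w_ew_{e'}\exp\big(O(pj/L)\big)=O(p\,w_ew_{e'}).
\]

Suppose that no bad event occurs. Then all marked vertices are flippable, and every active constraint violated by $\chi$ is repaired. If another active constraint $e'$ becomes violated, let $v$ be its latest marked vertex, and let $e$ be a constraint for which $v$ was marked. Then $\sigma_e=-\sigma_{e'}$. Any other vertex of $e\cap e'$ would also be marked, and hence earlier than $v$, which contradicts the choice of $v$ in $e\cap B$. So a bad event of the second type occurs, a contradiction.

Regard each pair $(\chi_u,\tau_u)$ as one variable. By~\eqref{eq:last}, its load is at most
\[
O(d_u/k)+O(p)\sum_{e\in\cA:\,u\in e}w_e\,d(e\cap B)\lesssim\frac\mu k\,d_u.
\]
So this load is at most $\pi_u/8$, where $\pi=L^C(\mu/k)d$ for a suitable absolute constant $C$. By~\eqref{eq:final},
\[
\|\pi\|\lesssim\frac{\sqrt\rho\,\mu^2}{k}=k^{0.022-1/44}.
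\]
The exponent is negative, so $\|\pi\|\le1/L$. By~\eqref{eq:last}, every active $e$ has $\pi(e)\le1$. The variables of any bad event therefore have total load at most $1/4$, and Lemma~\ref{lem:LLL} applies.

Take the product distribution conditioned on the absence of bad events. We have shown (i). For (ii), write $\phi_v=\inf\phi_v+(\phi_v-\inf\phi_v)$, expand the product, and apply Lemma~\ref{lem:LLL} to each of the resulting nonnegative terms.
\end{proof}

\subsection{The inactive constraints}

Consider the full experiment: run Algorithm~\ref{alg} and, if $\cS$ occurs, sample from the distribution in Lemma~\ref{lem:finish}. Call $e\in\cF$ \emph{threatened} if $\cS$ occurs and every $v\in e$ either has $\chi_v=\sigma_e$ or is flippable. Only threatened constraints can be violated after the recoloring.

\begin{lemma}\label{lem:mgf}
Condition on the history up to the start of the experiment, or up to a moment when a test is run. Let $A$ and $w_e$ refer to that moment, let $h\in[0,1]^A$, and put $Y=\sum_{v\in A}h_v\xi_v$. Then
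\begin{equation}\label{eq:mgf1}
\E\big[\one[\cS]\exp(\pm Y)\big]\le\exp\big(3\|h\|^2+6\|h\|\big),
\end{equation}
and every $e\in\cF$ satisfies
\begin{equation}\label{eq:mgf2}
\E\big[\one[e\text{ is threatened}]\exp(-\sigma_eY-\pi(e))\big]\le2k^{12}w_e\exp\big(3\|h\|^2+6\|h\|-h(e)/2\big).
\end{equation}
\end{lemma}

\begin{proof}
First condition further on the whole run of the algorithm, and assume $\cS$. We apply Lemma~\ref{lem:finish}(ii) to the vertices that are still uncolored.

For such a vertex $v\notin e$, take $\phi_v=\exp(-\sigma_eh_v\xi_v)$. Then $\E_0\phi_v\le\exp(h_v^2)$ by~\eqref{eq:hoeff}, and $\inf\phi_v\ge\exp(-3h_v)\E_0\phi_v$. The factor corresponding to $v$ is thus at most $\exp(h_v^2+6\pi_vh_v)$.

For $v\in e$, multiply the same function by the indicator that $\chi_v=\sigma_e$ or $v$ is flippable. Since $h_v\le1$, the corresponding factor is at most
\[
\exp(\pi_v)\,\E_0\phi_v\le\frac{1+\sigma_ex_v}{2}\exp\Big(\pi_v-\frac{h_v}2\Big)\big(1+6p\,\one[v\in B]\big).
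\]
We have $\langle\pi,h\rangle\le\|h\|$ and $(1+6p)^{|e\cap B|}\le k^{12}$. So the conditional expectation of the random variable in~\eqref{eq:mgf2} is at most $k^{12}\exp(3\|h\|^2+6\|h\|-h(e)/2)$ times the final value of
\[
G=w_e(x)\exp\bigg(\sum_{v\in A\text{ already colored}}\Big(-\sigma_eh_v\xi_v+\frac{h_v}{2}\one[v\in e]-3h_v^2\Big)\bigg).
\]
Here $x$ is the running state, while $A$ is the fixed set in the statement. Initially $G=w_e$. By Lemma~\ref{lem:weights}, each round multiplies its expectation by at most $1+\alpha$. As $(1+\alpha)^{i_*}\le2$, this proves~\eqref{eq:mgf2}.

For~\eqref{eq:mgf1}, use $\phi_v=\exp(\pm h_v\xi_v)$ for every vertex left uncolored, and use~\eqref{eq:hoeff} at each coloring step.
\end{proof}

\begin{lemma}\label{lem:test}
Suppose that a test $(z,b)$ with $\|z\|=1$ is run. Conditional on the history up to that moment, the probability that some threatened constraint $e$ has $z(e)\ge\max\{b,\pi(e)\}$ is at most $k^{13}\exp(-b^2/625)$.
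\end{lemma}

\begin{proof}
Let $\theta=b/25\ge20$, and apply Lemma~\ref{lem:mgf} with $h_v=\min\{1,\theta z_v\}$. Then $3\|h\|^2+6\|h\|\le4\theta^2$. Since $\min\{1,s\}\ge s-s^2/4$, we also have $h(e)\ge\theta z(e)-\theta^2/4$.

By~\eqref{eq:mgf1}, the probability that $\cS$ occurs and $|Y|>5\theta^2$ is at most $2\exp(-\theta^2)$. Now fix $e$ with $z(e)\ge25\theta$. By~\eqref{eq:mgf2}, the probability that $e$ is threatened, $|Y|\le5\theta^2$, and $\pi(e)\le z(e)$ is at most
\[
2k^{12}w_e\exp\Big(9\theta^2+\frac{\theta^2}8+z(e)-\frac{\theta z(e)}2\Big)\le2k^{12}w_e\exp(-\theta^2).
\]
Summing over $e$ and using $\sum_{e\in\cF}w_e\le L^2\mu$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
No constraint fails a test whose vector is zero, so we may normalize all test vectors to have norm $1$. The experiment runs at most $i_*k^{62}+2$ tests with $b=L$, and at most $i_*\exp(50tL)$ tests with $b=L\sqrt t$. By Lemma~\ref{lem:test}, with probability $1-o(1)$ the event described there occurs for none of them.

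Next, apply~\eqref{eq:mgf2} at the start of the experiment with $h=0$. By hypothesis (ii), the expected number of threatened constraints $e\in\cF\setminus\cF_0$ with $\pi(e)\le1$ is $O(k^{-3})$.

By Lemma~\ref{lem:success}, we can therefore fix an outcome in which $\cS$ and the conclusion of Lemma~\ref{lem:finish}(i) hold, no test produces the event in Lemma~\ref{lem:test}, and no $e\in\cF\setminus\cF_0$ with $\pi(e)\le1$ is threatened. We claim that every threatened constraint $e$ is active.

Suppose that $\pi(e)>1$. Then $z=d/\|d\|=\pi/\|\pi\|$ satisfies $z(e)\ge L\pi(e)\ge\max\{L,\pi(e)\}$, which we have excluded for the final test $(d,L)$. Hence $\pi(e)\le1$, and so $e\in\cF_0$. If $e$ had failed a test $(z,b)$, we would have $z(e)>b\ge\pi(e)$, which is also excluded. So $e$ is active.

The recoloring in Lemma~\ref{lem:finish}(i) now gives a coloring that violates no member of $\cF$.
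\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Theorem~\ref{thm:main} shows that the exponent $1/2$ is not the truth for property B, but it remains far from the order suggested by Erd\H{o}s and Lov\'asz.

\begin{problem}
Is $m(k,2)\ge k^{1-o(1)}2^k$?
\end{problem}

Our procedure shortens a typical constraint by the factor $\rho=k^{-1/22}$ while keeping the degrees close to their initial bound in $\ell_2$. A natural approach to this problem is to continue until the constraints have size $k^{o(1)}$. The main obstacle is the set of withheld vertices. They would eventually have to be colored, and our control of the resulting fluctuations requires the colored vertex to have small degree.

The tests rely on a bound on the total weight, so our argument does not improve the local theorem of Radhakrishnan and Srinivasan~\cite{RS}. That theorem gives $2$-colorability when each edge meets at most $c\sqrt{k/\log k}\,2^k$ others, for a small constant $c>0$.

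\begin{problem}
Is there $c>0$ such that, for all large $k$, every $k$-uniform hypergraph in which each edge meets at most $k^{1/2+c}2^k$ other edges is $2$-colorable?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Bansal} N. Bansal, \emph{Constructive algorithms for discrepancy minimization}, Proc. 51st FOCS (2010), 3--10.

\bibitem{Beck} J. Beck, \emph{On 3-chromatic hypergraphs}, Discrete Math. 24 (1978), 127--137.

\bibitem{CK} D. Cherkashin and J. Kozik, \emph{A note on random greedy coloring of uniform hypergraphs}, Random Structures Algorithms 47 (2015), 407--413.

\bibitem{DLMVY} A. Dhawan, L. Li, A. Methuku, M.-Q. Vo, and K. Yuan, \emph{Random independent sets in uncrowded hypergraphs}, arXiv:2610.08707.

\bibitem{DMV} A. Dhawan, A. Methuku, and M.-Q. Vo, \emph{List coloring uncrowded hypergraphs at the shattering threshold}, arXiv:2606.18048.

\bibitem{Eldan} R. Eldan, \emph{Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation}, Probab. Theory Related Fields 176 (2020), 737--755.

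\bibitem{E1} P. Erd\H{o}s, \emph{On a combinatorial problem}, Nordisk Mat. Tidskr. 11 (1963), 5--10.

\bibitem{E2} P. Erd\H{o}s, \emph{On a combinatorial problem II}, Acta Math. Acad. Sci. Hungar. 15 (1964), 445--447.

\bibitem{E3} P. Erd\H{o}s, \emph{On a combinatorial problem III}, Canad. Math. Bull. 12 (1969), 413--416.

\bibitem{EH} P. Erd\H{o}s and A. Hajnal, \emph{On a property of families of sets}, Acta Math. Acad. Sci. Hungar. 12 (1961), 87--123.

\bibitem{EL} P. Erd\H{o}s and L. Lov\'asz, \emph{Problems and results on 3-chromatic hypergraphs and some related questions}, in Infinite and Finite Sets, North-Holland, 1975, 609--627.

\bibitem{ERT} P. Erd\H{o}s, A. L. Rubin, and H. Taylor, \emph{Choosability in graphs}, Congr. Numer. 26 (1980), 125--157.

\bibitem{F} D. A. Freedman, \emph{On tail probabilities for martingales}, Ann. Probab. 3 (1975), 100--118.

\bibitem{HSS} B. Haeupler, B. Saha, and A. Srinivasan, \emph{New constructive aspects of the Lov\'asz Local Lemma}, J. ACM 58 (2011), Article 28.

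\bibitem{KW} D. J. Kleitman and K. J. Winston, \emph{On the number of graphs without 4-cycles}, Discrete Math. 41 (1982), 167--172.

\bibitem{LM} S. Lovett and R. Meka, \emph{Constructive discrepancy minimization by walking on the edges}, SIAM J. Comput. 44 (2015), 1573--1582.

\bibitem{Pisier} G. Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, \'Ecole Polytechnique, Expos\'e V.

\bibitem{P} A. Pluh\'ar, \emph{Greedy colorings of uniform hypergraphs}, Random Structures Algorithms 35 (2009), 216--221.

\bibitem{RS} J. Radhakrishnan and A. Srinivasan, \emph{Improved bounds and algorithms for hypergraph 2-coloring}, Random Structures Algorithms 16 (2000), 4--32.

\bibitem{RC} A. M. Raigorodskii and D. D. Cherkashin, \emph{Extremal problems in hypergraph colourings}, Russian Math. Surveys 75 (2020), 89--146.

\bibitem{YZ} J. Yu and J. Zhang, \emph{Random independent sets in triangle-free and linear Berge-$C_4$-free hypergraphs}, arXiv:2610.06499.

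\bibitem{Zhang} T. Zhang, \emph{Covering number bounds of certain regularized linear function classes}, J. Mach. Learn. Res. 2 (2002), 527--550.

\end{thebibliography}

\end{document}
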